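\documentclass[11pt]{article}
\usepackage[a4paper, margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Prb}{\mathbb P}
\newcommand{\W}{\mathsf W}

\title{Induced subdivisions in graphs of girth seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for all sufficiently large $k$, every graph with minimum degree at least $k$ and girth at least $7$ contains an induced subdivision of $K_{k+1}$, and that girth $6$ does not suffice. This determines the optimal girth in a problem of K\"uhn and Osthus (attributed to Shi) for all but finitely many $k$. We also show that girth $115$ suffices for every $k\ge3$. The best previous bounds, due to Kuang and Wang, were $21000$ for large $k$ and $8\cdot10^6$ in general.
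\end{abstract}

\section{Introduction}

A graph is a subdivision of $H$ if it arises from $H$ by inserting vertices of degree two into edges. Bollob\'as and Thomason \cite{BT} and Koml\'os and Szemer\'edi \cite{KS} showed that average degree of order $k^2$ forces a subdivision of $K_k$, and complete bipartite graphs show that this order is correct.

Much smaller degrees suffice in the absence of short cycles. Liu and Montgomery \cite{LM} obtained a linear bound for $C_4$-free graphs. Mader \cite{Mader98} proved that minimum degree $k$, which is the least possible, forces a subdivision of $K_{k+1}$ once the girth is large, and he asked whether girth five is enough \cite{Mader99}. K\"uhn and Osthus showed that girth $15$ suffices for large $k$ \cite{KO02} and that girth $27$ suffices for all $k$ \cite{KO06}. They also recorded the induced version of the question.

\begin{problem}[Shi; see \cite{KO06}]
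For $k\ge3$, let $h(k)$ be the least $g$ such that every graph with minimum degree at least $k$ and girth at least $g$ contains an induced subdivision of $K_{k+1}$. Is $h(k)$ finite?
\end{problem}

Gir\~ao and Hunter \cite{GH} proved that $h(k)\le10^8$ for $k\ge10^8$. The full range was then covered by the following result.

\begin{theorem}[Kuang and Wang \cite{KW}]\label{thm:KW}
For every $k\ge3$, we have $h(k)\le8\cdot10^6$.
\end{theorem}

Kuang and Wang remark that their argument gives $h(k)\le21000$ for $k\ge8500$. They also show that $h(q+1)\ge7$ for odd prime powers $q\ge5$, and leave the optimal girth open. For small girth, Hunter, Milojevi\'c, Morawski and Sudakov \cite{HMMS} showed that $C_6$-free graphs of average degree $Ck\log^5k$ contain an induced subdivision of $K_k$. Our main result determines $h(k)$ for all large $k$.

\begin{theorem}\label{thm:main}
There is a constant $k_0$ such that $h(k)=7$ for every $k\ge k_0$. In particular, every graph $G$ with $\delta(G)\ge k\ge k_0$ and $g(G)\ge7$ contains an induced subdivision of $K_{k+1}$.
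\end{theorem}

The constant $k_0$ is very large, and we do not determine $h(k)$ below it. However, a separate short argument improves Theorem~\ref{thm:KW} over its whole range.

\begin{theorem}\label{thm:all}
For every $k\ge3$, we have $h(k)\le115$.
\end{theorem}

The proofs in \cite{GH,KW} contract large trees and work in an auxiliary graph. Girth seven leaves no room for this: the graph may have only $O(k^3)$ vertices, while the subdivision has $\Omega(k^2)$ vertices, each with at least $k$ neighbors in the graph. Instead, we place the branch vertices on a double star and join their neighbors by well-spread random walks. These walks come from a fractional version of the ball-growing argument known from graph spanners \cite{ADDJS}. Each of them meets a bounded number of the others in expectation. We remove these conflicts by a weighted random greedy process, in the spirit of \cite{AKS,Joh}.

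\subsection{Applications}

The following consequence for coloring is immediate. It includes an induced form of Haj\'os' conjecture for graphs of girth at least seven and large chromatic number.

\begin{corollary}
Let $G$ have no induced subdivision of $K_r$, where $r\ge4$. If $g(G)\ge115$, or if $r>k_0$ and $g(G)\ge7$, then $G$ is $(r-2)$-degenerate, and hence $(r-1)$-colorable.
\end{corollary}

Theorem~\ref{thm:main} also gives progress on Mader's question about ordinary subdivisions: for large $k$, it lowers the girth bound of \cite{KO02} from $15$ to $7$.

\medskip
Section~\ref{sec:prelim} collects our tools. In Section~\ref{sec:clean} we remove the vertices of very large degree, and in Section~\ref{sec:links} we construct the random walks. The upper bound of Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Theorem~\ref{thm:all} in Section~\ref{sec:all}. The last section contains the lower bound and an open problem.

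\paragraph{Notation.}
We write $|G|$, $e(G)$, $\delta(G)$, $\Delta(G)$ and $g(G)$ for the order, size, minimum degree, maximum degree and girth of $G$, and $N[v]$ for the closed neighborhood of $v$. Two vertices \emph{touch} if they are equal or adjacent, and two sets touch if they contain touching vertices. For nonnegative functions $f,f'$ on $V(G)$, put
\[
f(S):=\sum_{x\in S}f(x),\qquad \langle f,f'\rangle:=\sum_{x\text{ touches }y}f(x)f'(y),\qquad \|f\|_*:=\|f\|_1^{2/3}\|f\|_\infty^{1/3}.
\]
Inequalities between measures are pointwise, and $|\mu|$ is the total mass of $\mu$. We write $\W_y$ for the law of the simple random walk from $y$, and set $\pi(y):=\deg(y)/(2e(G))$. The stationary law $\W:=\sum_y\pi(y)\W_y$, on walks of any fixed length, is invariant under reversal. In Sections~\ref{sec:clean}--\ref{sec:main}, $d$ is sufficiently large and implied constants are absolute. Logarithms are natural.

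\section{Preliminaries}\label{sec:prelim}

A graph is \emph{$d$-degenerate} if each of its nonempty subgraphs has a vertex of degree at most $d$. Such a graph is $(d+1)$-colorable and has an orientation with all out-degrees at most $d$. A minimal induced subgraph with minimum degree at least $d$ is $d$-degenerate.

We use three concentration inequalities.

\begin{lemma}\label{lem:conc}
Let $x>0$.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item \textup{(Chernoff \cite{AS})} A sum of independent indicators with mean $\mu$ is at most $\mu-x$ with probability at most $\exp(-x^2/(2\mu))$.
\item \textup{(McDiarmid \cite{McD})} Suppose that a function of independent variables has mean $\mu$ and changes by at most $c_i$ with the $i$th variable. Then it is at most $\mu-x$ with probability at most $\exp(-2x^2/\sum c_i^2)$.
\item \textup{(Freedman \cite{Fre})} Suppose that a martingale has increments at most $R$ and that its conditional variances always sum to at most $V$. Then it ever exceeds its initial value by $x$ with probability at most $\exp(-x^2/(2V+2Rx))$.
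\end{enumerate}
\end{lemma}

We also need the following results on subdivisions and connectivity. A graph is \emph{$k$-linked} if any $k$ disjoint pairs of its vertices can be joined by disjoint paths.

\begin{theorem}[\cite{BT,KS}]\label{thm:BT}
A graph $H$ with no subdivision of $K_k$ has $O(k^2|H|)$ edges.
\end{theorem}

\begin{theorem}[Mader; see {\cite[Theorem 1.4.3]{Die}}]\label{thm:Mader}
For every integer $q\ge1$, a graph $H$ with average degree at least $4q$ has a $(q+1)$-connected subgraph $H'$ with $e(H')/|H'|>e(H)/|H|-q$.
\end{theorem}

\begin{theorem}[Thomas and Wollan \cite{TW}]\label{thm:TW}
A $2k$-connected graph $H$ with at least $5k|H|$ edges is $k$-linked.
\end{theorem}

\begin{theorem}[Trotignon and Vu\v{s}kovi\'c \cite{TV}]\label{thm:TV}
Every graph with minimum degree at least $3$ and girth at least $5$ contains an induced subdivision of $K_4$.
\end{theorem}

In a graph of girth at least seven, two vertices are joined by at most one non-backtracking walk of length at most three. We record two consequences. The first is a weighted form of a bound of de Caen and Sz\'ekely \cite{dCS}.

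\begin{lemma}\label{lem:girth}
If $g(G)\ge7$, then $\langle f,f'\rangle\le9\bigl(\|f\|_*\|f'\|_*+\|f\|_1\|f'\|_\infty+\|f\|_\infty\|f'\|_1\bigr)$ for all $f,f'\ge0$.
\end{lemma}

\begin{proof}
Let $X,Y\subseteq V(G)$, and regard the $m$ adjacent pairs in $X\times Y$ as a bipartite graph on disjoint copies of $X$ and $Y$. Suppose that $p:=m/(4|X|)$ and $q:=m/(4|Y|)$ both exceed $2$. Repeatedly deleting vertices of $X$ of degree below $p$ and vertices of $Y$ of degree below $q$ removes at most $m/2$ edges. Counting non-backtracking walks of length three from a remaining vertex of $X$ gives $|Y|\ge p^2q/4$, that is, $m^3\le256|X|^2|Y|^2$. So in all cases $\langle 1_X,1_Y\rangle\le9((|X||Y|)^{2/3}+|X|+|Y|)$. Now integrate over the level sets of $f$ and $f'$, noting that $\int_0^\infty|\{f>s\}|^{2/3}\,ds\le\|f\|_*$ by H\"older's inequality.
\end{proof}

A step of a walk is a \emph{$v$-descent} if it starts within distance three of $v$ and moves closer to $v$.

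\begin{lemma}\label{lem:walk}
Let $g(G)\ge7$ and $\delta(G)\ge d/3$. Let $(X_t)$ be a simple random walk from any vertex, and let $v\in V(G)$.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item Given the past, each step is a $v$-descent with probability at most $3/d$. If none of the first $t$ steps is one, then $\dist(X_t,v)\ge\min\{3,\dist(X_0,v)+t\}$.
\item For $t\ge6$, we have $\Prb(X_t=v)\le540d^{-3}$ and $\Prb(X_t\in N[v])\le540d^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
At most one $v$-descent starts at any vertex, and every other step starting within distance two of $v$ moves away from $v$. This gives (i). For (ii) we may assume $t=6$. A walk of length six ending within distance $j\le1$ of $v$ has at least $3-j$ descents: either it visits a vertex at distance at least three, or each of its steps changes the distance by one. This has probability at most $\binom6{3-j}(3/d)^{3-j}$.
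\end{proof}

\section{Graphs without induced subdivisions of complete graphs}\label{sec:clean}

In this section, $G$ is a $d$-degenerate graph with $n$ vertices, $\delta(G)\ge d$, $g(G)\ge7$ and no induced subdivision of $K_{d+1}$. For $X\subseteq V(G)$, let $X^+$ be the set of vertices outside $X$ with at least two neighbors in $X$. The first lemma uses the sampling argument of \cite{GH}.

\begin{lemma}\label{lem:pairs}
Let $B\subseteq V(G)$, and let $\mathcal P$ be a family of pairwise non-touching paths in $G-B$. Suppose that each path has at most $2d$ neighbors in $B$ and is assigned a pair of them, with no pair assigned twice. Then $|\mathcal P|=O(d^3|B|)$. Moreover, $|B^+|\le d^5|B|$.
\end{lemma}

\begin{proof}
Discard the at most $d|B|$ paths whose pair is an edge, and orient $G$ with out-degrees at most $d$. Choose each vertex of $B$ independently with probability $1/d$. The set $R$ of chosen vertices with no chosen out-neighbor is independent. With probability at least $d^{-2}(1-1/d)^{4d}=\Omega(d^{-2})$, the neighbors in $R$ of a given path are exactly its pair. The pairs for which this happens form a graph $H$ on $R$. A subdivision of $K_{d+1}$ in $H$ would give an induced one in $G$, so $e(H)=O(d^2|R|)$ by Theorem~\ref{thm:BT}. Taking expectations proves the first assertion.

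By degeneracy, at most $|B|$ vertices of $B^+$ have more than $2d$ neighbors in $B$. The others split into $d+1$ independent sets. As $G$ is $C_4$-free, the first assertion applies to each of these sets, viewed as a family of one-vertex paths.
\end{proof}

The next lemma bounds the maximum degree while almost all vertices keep degree at least $d$.

\begin{lemma}\label{lem:clean}
The graph $G$ has an induced subgraph $J$ with $d/3\le\delta(J)\le\Delta(J)\le d^{100}$ in which only $O(|J|/\sqrt d)$ vertices have degree less than $d$.
\end{lemma}

\begin{proof}
Let $B$ be the set of vertices of degree greater than $d^{100}$, so $|B|\le2nd^{-99}$. We claim that $e(B,V(G)\setminus B)\le n/\sqrt d$. Suppose not. Let $X$ consist of $B^+$ and all vertices of degree greater than $d^{12}$, and put $Y:=X\cup X^+$. By Lemma~\ref{lem:pairs} and degeneracy,
\[
|X|\le3nd^{-11},\qquad |Y\cup Y^+|\le5n/d,\qquad e(B,B^+)\le n/d.
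\]
So at least $n/(2\sqrt d)$ vertices $a\notin Y\cup Y^+$ have a neighbor in $B$. All other neighbors of such a vertex lie outside $Y$, and each of them has at most one neighbor in $X$. Hence $G-X$ contains at least $nd^{3/2}/3$ paths $ayu$ in which $a$ has a neighbor in $B$.

Let $B'$ be a uniformly random subset of $B$. Call such a path \emph{clean} if $a$ has a neighbor in $B'$ but $y$ and $u$ do not. Each of $a,y,u$ has at most one neighbor in $B$, and these neighbors are distinct, so we can fix $B'$ with at least $nd^{3/2}/24$ clean paths. Since $\Delta(G-X)\le d^{12}$, at least $nd^{-24}$ vertices $u$ are the last vertex of at least $d+1$ clean paths. Among them we find $nd^{-85}$ at pairwise distance at least six in $G-X$.

For each such $u$, take $d+1$ clean paths ending at $u$. They form a tree, and these trees are pairwise non-touching. By the girth condition, the first vertices of the paths have $d+1$ distinct neighbors in $B'$, which form a set $S_u$. Each pair in $S_u$ is the full neighborhood in $B'$ of a path in the tree. Go through the vertices $u$ and assign to each a pair in $S_u$ that has not yet been assigned. By Lemma~\ref{lem:pairs}, this fails at some $u$. Then every pair in $S_u$ has been assigned to a tree of its own. Joining the non-adjacent pairs through their trees gives an induced subdivision of $K_{d+1}$. This contradiction proves the claim.

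Now delete $B$, and then repeatedly delete vertices of degree below $d/3$. Let $Z$ be the set deleted in the second phase, and let $J$ be what remains. Then
\[
e(G[Z])+e(Z,V(J))\le d|Z|/3\quad\text{and}\quad 2d|Z|/3\le e(B,Z)+e(G[Z]).
\]
Thus $e(Z,V(J))\le d|Z|/3\le n/\sqrt d$. So $|J|\ge n/2$, and at most $2n/\sqrt d$ vertices of $J$ have lost a neighbor.
\end{proof}

\section{Random links}\label{sec:links}

In this section, $g(G)\ge7$ and $d/3\le\delta(G)\le\Delta(G)\le d^{100}$. We first show that random walks from the two ends of a short random path can often be continued until they meet, while spreading out at a geometric rate. No connectivity or expansion is assumed.

Let $a\ge1$, and let $\mathsf F\le2a\W$ be a probability measure on walks of a fixed length $k\in\{4,5\}$. Sample a walk from $\mathsf F$ and extend it by $12$ independent simple random steps at each end. We call the result a \emph{block}; it has length $b:=k+24$.

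\begin{lemma}\label{lem:meet}
Let $\rho\ge2$. There are functions $r_{y,t}\ge0$ on $V(G)$, for $y\in V(G)$ and $t\ge0$, with the following properties. For each block $\beta$, with ends $y$ and $y'$, there is a measure $\mathsf L_\beta$ on pairs of walks $(Y_t),(Y'_t)$ that start at $y,y'$ and have the same last vertex, such that:
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item $|\mathsf L_\beta|\le1$, and the expectation of $|\mathsf L_\beta|$ is at least $1/3$;
\item $\mathsf L_\beta(Y_t=z)\le r_{y,t}(z)$ and $\mathsf L_\beta(Y'_t=z)\le r_{y',t}(z)$ for all $t$ and $z$.
\end{enumerate}
Moreover, for all $u,t,z$, the function $\nu_{u,t}:=\sum_y\W_u(X_6=y)\,r_{y,t}$ satisfies
\begin{equation}\label{eq:nu}
\|\nu_{u,t}\|_1\le11\rho,\qquad\|\nu_{u,t}\|_\infty=O(a\rho^{4-t/30}d^{-3}),\qquad\nu_{u,t}(N[z])=O(a\rho10^td^{-2}).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathsf Q\le2a\W$ be the average of the laws of the block and of its reverse. Call $y$ \emph{rich} if $\mathsf Q$ starts at $y$ with probability at least $\pi(y)/100$. In that case, the law $\mathsf Q_y$ conditioned on starting at $y$ satisfies $\mathsf Q_y\le200a\W_y$.

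Put $C:=2\cdot10^7$ and $i(t):=\lfloor(t-6)/b\rfloor$. An \emph{$m$-fan} at a rich vertex $y$ is a probability measure on walks $(Y_t)$ of length $mb$ from $y$ with two properties. First, if $m\ge1$, the first $b$ steps have law at most $10\mathsf Q_y$. Second, for $6\le t\le mb$ and every $z$,
\begin{equation}\label{eq:fan}
\Prb(Y_t=z)\le Cad^{-3}\rho^{-i(t)},\qquad\Prb(Y_t\in N[z])\le Cad^{-2}10^{i(t)}.
\end{equation}
A $0$-fan exists and $G$ is finite, so there is a largest $m=m(y)$ for which an $m$-fan at $y$ exists. Fix such a fan $\mathsf P_y$. A block from $y$ to $y'$ is \emph{upward} if both ends are rich and $m(y')\ge m(y)$. As $\mathsf Q$ is invariant under reversal, the upward blocks have $\mathsf Q$-measure at least $0.49$.

Fix a rich $y$ and write $m=m(y)$. Define a measure $\mathsf M_y$ as follows: take a block from $\mathsf Q_y$ restricted to upward blocks, and continue from its end $y'$ by the first $mb$ steps of $\mathsf P_{y'}$. For $t\ge b+6$, this measure satisfies \eqref{eq:fan} with $i(t)-1$ in place of $i(t)$. For $6\le t<b+6$, it satisfies \eqref{eq:fan} with $C/10$ in place of $C$, by Lemma~\ref{lem:walk}. Indeed, for $t\le b$ we use $\mathsf Q_y\le200a\W_y$. For $t>b$ we use that the last $12$ steps of a block are simple random steps and that the next $b$ steps have law at most $2000a\W_{y'}$.

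For $t=b+6,\dots,(m+1)b$ in turn, call $(t,z)$ \emph{crowded} if the walks with $Y_t=z$ that have not yet been removed have mass greater than $Cad^{-3}\rho^{-i(t)}/10$. In that case remove them, and let $\mathsf K_{t,z}$ be the restriction of $\mathsf M_y$ to them. If mass at least $1/10$ remained at the end, normalizing would give an $(m+1)$-fan at $y$. Hence the removed mass is at least $|\mathsf M_y|-1/10$.

For an upward block $\beta$ from $y$ to $y'$, define $\mathsf L^0_\beta$ as follows. Sample $(Y'_t)$ from $\mathsf P_{y'}$ and stop it at the first $t$ for which $(t+b,Y'_t)$ is crowded for $y$; discard it if there is no such $t$. Then sample $(Y_s)$ from the normalization of $\mathsf K_{t+b,Y'_t}$ and stop it at time $t+b$. For other blocks, put $\mathsf L^0_\beta:=0$. A walk of $\mathsf M_y$ is removed exactly when it passes through a crowded pair, so the $\mathsf Q$-expectation of $|\mathsf L^0_\beta|$ is at least $0.49-0.1$.

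If $(t+b,z)$ is crowded, then \eqref{eq:fan} gives $\mathsf P_{y'}(Y'_t=z)\le10\rho|\mathsf K_{t+b,z}|$. So before stopping, $(Y_s)$ has law at most $10\rho\sum_{t,z}\mathsf K_{t,z}\le10\rho\mathsf M_y$. Put
\[
r_{y,t}(z):=(\mathsf P_y+10\rho\mathsf M_y)(Y_t=z)
\]
for rich $y$, and $r_{y,t}:=0$ otherwise. Let $\mathsf L_\beta$ be the average of $\mathsf L^0_\beta$ and the corresponding measure for the reverse of $\beta$, with its two walks interchanged. Then (i) and (ii) hold. For $t\ge6$, the bounds \eqref{eq:nu} already hold for each $r_{y,t}$, since $i(t)\ge t/30-2$. For $t<6$, we have $r_{y,t}(z)=O(a\rho)\W_y(X_t=z)$, and \eqref{eq:nu} follows from Lemma~\ref{lem:walk} at time $6+t$.
\end{proof}

We now describe where the branch vertices will lie. Let $T$ be the following tree. It has adjacent nodes $x_1,x_2$, regarded as parents of each other. Each $x_i$ has a set $A_i=W_{x_i}$ of $d-1$ further children, and each $v\in A:=A_1\cup A_2$ has a set $W_v$ of $d-1$ children. Put $T_0:=\{x_1,x_2\}\cup A$. A \emph{demand} is a pair of nodes at distance $4$ or $5$ in $T$.

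Define a random homomorphism $\psi:T\to G$. The pair $(\psi(x_1),\psi(x_2))$ is a uniformly random ordered edge. Working outwards, map the nodes of $W_v$ to uniformly random neighbors of $\psi(v)$ other than the image of the parent of $v$. Do this without repetition if $\deg\psi(v)\ge d$, and independently otherwise. Each node has image with law $\pi$, and each transition probability along a path exceeds that of the simple random walk by a factor of at most $1+O(1/d)$. Hence
\begin{equation}\label{eq:psi}
\text{the image of each path of $T$ has law at most $2\W$.}
\end{equation}
Call $\psi$ \emph{proper} if $\psi(x_1)$ and $\psi(x_2)$ have degree at least $d$. Then $\psi(T)$ is an induced tree, as $g(G)\ge7$. Two nodes have the same image only if they are children of a node whose image has degree less than $d$. We identify nodes with their images.

Put $\ell:=\lfloor10^{-3}\log d\rfloor$. Let $K$ and then $a_0$ be sufficiently large absolute constants. In particular, $a_0^{1/18000}\ge2$ and $a_0^{\ell/6000}\ge d^{1000}$.

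\begin{definition}
Let $\psi$ be proper, and let $\{w,w'\}$ be a demand. Consider a random pair of walks $(X_t),(X'_t)$ of length at least $12$ that start at $w,w'$ and have the same last vertex. Let $P$ be the set of all $X_t$ and $X'_t$ with $t\ge1$. Let $B(P)$ be the set of $v\in A\setminus\{w,w'\}$ such that $P$ touches $W_v\setminus\{w,w'\}$. The pair is an \emph{$a$-link} if the following hold, as do their analogues for $(X'_t)$.
\begin{enumerate}[label=\textup{(L\arabic*)},nosep]
\item $P$ never touches $T_0\setminus\{w,w'\}$, and $|B(P)|\le10^7$ always.
\item $\Prb(v\in B(P))\le d^{-0.01}$ for every $v$.
\item For every $z$, the probability $\Prb(X_t=z)$ is at most $Kd^{-t}$ for $t\in\{1,2\}$, and at most $Ka^{1.03-t/6000}d^{-3}$ for $t\ge3$.
\item $\Prb(X_t\in N[z])\le d^{-1/2}$ for $1\le t\le\ell$ and every $z\ne w$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:link}
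Fix a demand $\{w,w'\}$, and let $a_0\le a\le d^{1.1}$. The event that $\psi$ is proper and $\{w,w'\}$ has no $a$-link has probability less than $1/a$.
\end{lemma}

\begin{proof}
Suppose not, and condition $\psi$ on this event. By \eqref{eq:psi}, the image of the $w,w'$-path of $T$ has a law $\mathsf F\le2a\W$. Apply Lemma~\ref{lem:meet} with $\rho:=a^{1/200}$. Run simple random walks $X_0,\dots,X_{12}$ and $X'_0,\dots,X'_{12}$ from $w$ and $w'$, which gives a block $\beta$. Then continue them according to $\mathsf L_\beta$, and declare failure with the remaining probability. The experiment succeeds with probability at least $1/3$. We list five bad events for $(X_t)$, and exclude the same ones for $(X'_t)$.

\smallskip\noindent
\emph{(1) The walk $X_1,\dots,X_{12}$ touches $T_0\setminus\{w\}$, or one of the first $12$ steps backtracks.} Suppose that these steps include no $x_1$- or $x_2$-descent. By Lemma~\ref{lem:walk}, each $X_t$ with $1\le t\le12$ then has distance at least three from $x_1$ and $x_2$. The only exception is $X_1$ when $w\in A$, and this vertex touches only $w$ in $T_0$. So (1) has probability $O(1/d)$.

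\smallskip\noindent
\emph{(2) The vertex $X_6$ takes a value $u$ with $\Prb(X_6=u)<\pi(u)/100$.} This has probability at most $1/100$.

\smallskip
Condition on any other value $X_6=u$. For each node $\xi$, the walk from $X_6$ back to $w$ and on through $T$ to $\xi$ had law at most $2a\W$ before this conditioning. So Lemma~\ref{lem:walk} gives
\begin{equation}\label{eq:node}
\Prb(\psi(\xi)=z\mid X_6=u)=O(ad^{-3})\quad\text{for all }z.
\end{equation}
Given $\psi$ and $X_0,\dots,X_6$, the probability of success with $X_{12+t}=z$ is at most $\nu_{u,t}(z)$. For $S\subseteq V(T)$, put $\tau_S(z):=\Prb(z\in\psi(S)\mid X_6=u)$. Then $X_{12+t}$ touches $S$ in a successful outcome with probability at most $\langle\tau_S,\nu_{u,t}\rangle$. We have $\|\tau_S\|_1\le|S|$ and $\|\tau_S\|_\infty=O(|S|ad^{-3})$. Together with \eqref{eq:nu}, Lemma~\ref{lem:girth} and the bound on $\Delta(G)$ give, respectively,
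\begin{align}
\langle\tau_S,\nu_{u,t}\rangle&=O\bigl(|S|(a^{0.68-t/18000}d^{-2}+a^{1.02}d^{-3})\bigr),\label{eq:near}\\
\langle\tau_S,\nu_{u,t}\rangle&=O\bigl(|S|\,d^{97}a^{1.02-t/6000}\bigr).\label{eq:far}
\end{align}

\noindent
\emph{(3) Some $X_{12+t}$ with $0\le t\le\ell$ touches $T_0$.} As $|T_0|=2d$, this has probability $o(1)$ by \eqref{eq:near}.

\smallskip\noindent
\emph{(4) Some $X_{12+t}$ with $t\ge10^6$ touches $T$.} Here $|T|\le2d^2$. The times $t>\ell$ contribute $o(1)$ by \eqref{eq:far}. If $a>d^{0.9}$, so do all times $t\ge10^6$. If $a\le d^{0.9}$, the times $10^6\le t\le\ell$ contribute $O(1/a)+o(1)$ by \eqref{eq:near}.

\smallskip
For the last event, put $\nu:=\sum_{t\le\ell}\nu_{u,t}$. By \eqref{eq:nu}, we have $\|\nu\|_1\le d^{0.01}$, $\|\nu\|_\infty\le d^{-1.87}$ and $\nu(N[z])\le d^{-0.88}$ for all $z$. Let $M:=\{z:\nu(N[z])\ge d^{-1.02}\}$. Lemma~\ref{lem:girth} gives
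\[
|M|d^{-1.02}\le\langle1_M,\nu\rangle\le9\bigl(|M|^{2/3}d^{-0.616}+|M|d^{-1.87}+d^{0.01}\bigr),
\]
so $|M|\le d^{1.25}$. Let $V_u$ be the set of vertices with at least $d^{0.8}$ neighbors in $M$. As $G$ is $C_4$-free, any $s$ of them have at least $sd^{0.8}-s^2$ neighbors in $M$ in total. Hence $|V_u|\le d^{1/2}$.

\smallskip\noindent
\emph{(5) The set $A$ meets $V_u$.} By \eqref{eq:node}, this has probability $O(d^{3/2}ad^{-3})=o(1)$.

\smallskip
All bad events together have probability at most $1/6$. So we can fix $\psi$ for which, with probability at least $1/6$, the experiment succeeds and no bad event occurs. We show that conditioning on this gives an $a$-link, a contradiction.

The first part of (L1) holds by (1), (3) and (4). By the girth condition, each vertex of $P$ puts at most one node of each $A_i$ into $B(P)$. So (4) gives $|B(P)|\le4(10^6+12)$.

For (L2), fix $v\in A\setminus\{w,w'\}$. If the first $12$ steps include no $v$-descent, then Lemma~\ref{lem:walk} shows that $X_1,\dots,X_{12}$ do not touch $W_v\setminus\{w\}$. So these steps contribute $O(1/d)$. Since $v\notin V_u$, the later steps contribute at most a constant times
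\[
\sum_{z\in W_v}\nu(N[z])\le d\cdot d^{-1.02}+d^{0.8}\cdot d^{-0.88}\le2d^{-0.02}.
\]
For $t\le12$, (L3) holds because the walk does not backtrack, and (L4) follows from Lemma~\ref{lem:walk}(i). For $t>12$, both follow from \eqref{eq:nu}.
\end{proof}

The last lemma of this section removes a bounded expected number of conflicts.

\begin{lemma}\label{lem:select}
Fix $\lambda\ge1$, and put $\eta:=d^{-1/3}$ and $s:=\log d$. Let $P_1,\dots,P_m$, with $m\le d^2$, be independent random vertex sets of size at most $s$, each with at most $\exp(s^3)$ possible values. Suppose that:
\begin{enumerate}[label=\textup{(S\arabic*)},nosep]
\item $\sum_i\Prb(y\in P_i)\le\eta$ for every vertex $y$;
\item $\Prb(P_i\text{ touches }Q)\le\eta$ whenever $Q$ is a possible value of some $P_j$ with $j\ne i$;
\item $\sum_{i,j\in I,\,i\ne j}\Prb(P_i\text{ touches }P_j)\le\lambda|I|$ for every $I\subseteq[m]$.
\end{enumerate}
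If $d$ is large in terms of $\lambda$, then there are random sets $P^*_1,\dots,P^*_m$, no two of which ever touch, such that $\Prb(P^*_i=P,\,P^*_j=Q)=O_\lambda\bigl(\Prb(P_i=P)\Prb(P_j=Q)\bigr)$ for $i\ne j$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\lambda$. By (S3), we can order the indices so that $\sum_{j<i}\Prb(P_i\text{ touches }P_j)\le\lambda$ for each $i$. Let $\Omega_i$ be the set of values $P$ of $P_i$ with $\sum_{j<i}\Prb(P_j\text{ touches }P)\le2\lambda$. By Markov's inequality, $\Prb(P_i\in\Omega_i)\ge1/2$. Let $\mu$ be the measure on the disjoint union of the $\Omega_i$ that agrees on $\Omega_i$ with the conditional law of $P_i$. It satisfies (S1) and (S2) with $2\eta$ in place of $\eta$. For $P\in\Omega_i$, let $\mathcal N(P)$ be the family of members of $\Omega_1,\dots,\Omega_{i-1}$ that touch $P$. Then $\mu(\mathcal N(P))\le L:=4\lambda$.

Start with weights $\omega:=\mu$. At step $j$, choose $P^*_j\in\Omega_j$ with probability proportional to $\omega$. For $P\in\Omega_i$ with $i>j$, let $q_j(P)$ be the probability that this choice touches $P$. Set $\omega(P)$ to zero if it does, and otherwise divide $\omega(P)$ by $1-q_j(P)$. Thus each $\omega(P)$ is a martingale, and the chosen sets do not touch. Abort as soon as $\omega(\Omega_i)<1/2$ for some $i$, or $\omega(\mathcal N(P))>L+1$ for some $P$.

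We claim that $\omega\le e^{4(L+1)}\mu$ throughout. Indeed, if step $j$ is carried out, then $q_j(P)=O(\eta)$ by induction and (S2). Also $\sum_{j'\le j}q_{j'}(P)\le2(L+1)$, because the weights on $\Omega_{j'}$ do not change from step $j'$ on. The claim follows.

Let $\mathcal A$ be one of the families $\Omega_i$ or $\mathcal N(P)$. The increments of the martingale $\omega(\mathcal A)$ are at most $O(\eta)$. When $\mathcal A=\Omega_i$, they are also at least $-O(\eta)$, by (S2). The sum of the conditional variances is at most a constant times
\[
\sum_R\mu(R)\,\mu\bigl(\{Q\in\mathcal A:R\in\mathcal N(Q)\}\bigr)^2\le s\sum_{(R,y,Q,Q')}\mu(R)\mu(Q)\mu(Q').
\]
Here we used the Cauchy--Schwarz inequality, and the last sum runs over $Q,Q'\in\mathcal A$, $R\in\mathcal N(Q)$ and $y\in R$ touching both $Q$ and $Q'$. Given $Q$, the sets $Q'$ that meet $Q$ have mass at most $2s\eta$ by (S1). So the terms with $Q\cap Q'\ne\varnothing$ sum to at most $2L^2s^2\eta$. If $Q$ and $Q'$ are disjoint, the girth condition leaves at most $2s^2$ choices for $y$. By (S1), these terms sum to at most $4L^2s^2\eta$.

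The total variance is therefore $O(s^3\eta)$. By Freedman's inequality, $\mathcal A$ causes the process to abort with probability $\exp(-\Omega(d^{1/3}/s^3))$. A union bound shows that it aborts with probability $o(1)$, and we condition on it not doing so. The final assertion holds because each step chooses any given $P$ with conditional probability $O(\mu(P))$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Here we prove that $h(d)\le7$ for large $d$. The matching lower bound is Proposition~\ref{prop:lower}.

\begin{proof}
Take a minimal counterexample, which is $d$-degenerate, and let $G$ be the induced subgraph given by Lemma~\ref{lem:clean}. The vertices of degree less than $d$ in $G$ have $\pi$-measure $O(d^{-1/2})$.

\medskip\noindent\textbf{Step 1. The tree.}
For proper $\psi$ and a demand $e$, let $a_e$ be the least number of the form $2^ja_0\le d^{1.1}$, with $j\ge0$, for which $e$ has an $a_e$-link. Call $e$ \emph{forbidden} if there is none. The map $\psi$ is proper with probability $1-o(1)$; condition on this. By Lemma~\ref{lem:link}, each demand is forbidden with probability $O(d^{-1.1})$, and $a_e^{0.9}$ has bounded expectation, where forbidden demands contribute zero.

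A node is \emph{bad} if it lies in more than $d^{1.95}$ forbidden demands. A non-adjacent pair $b,b'\in T_0$ is \emph{bad} if more than $d^{1.95}$ of the demands between $W_b$ and $W_{b'}$ are forbidden. Each node or pair involves $O(d^2)$ demands, so it is bad with probability $O(d^{-1.05})$. Call $v\in A$ \emph{usable} if it has degree at least $d$, lies in no bad pair, and has no bad child. By Markov's inequality, we can fix a proper $\psi$ such that no node of $A$ is bad, all but $o(d)$ nodes of $A$ are usable, and
\begin{equation}\label{eq:sum}
\sum_{e\text{ not forbidden}}a_e^{0.9}=O(d^4).
\end{equation}
Fix an $a_e$-link for each demand $e$ that is not forbidden.

\medskip\noindent\textbf{Step 2. The branch vertices.}
Declare each $v\in A$ \emph{open} independently with probability $2/3$. For each link, consider the probability that $B(P)$ contains no open node, as a function of the open set. By (L1), its mean is at least $c:=3^{-10^7}$. The status of $v$ changes it by at most $c_v:=\Prb(v\in B(P))$, and $\sum c_v^2\le10^7d^{-0.01}$ by (L1) and (L2). By the inequalities of McDiarmid and Chernoff, we can choose the open set so that all these probabilities are at least $c/2$ and each $A_i$ has at least $d/2$ usable open nodes. Condition every link on $B(P)$ containing no open node. Then (L3) and (L4) remain true up to a constant factor.

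Choose sets $S_1\subseteq A_1$ and $S_2\subseteq A_2$ of usable open nodes, of sizes $\lfloor(d-1)/2\rfloor$ and $\lceil(d-1)/2\rceil$. The $d+1$ branch vertices are the members of $\mathcal B:=\{x_1,x_2\}\cup S_1\cup S_2$. The \emph{terminals} of $b\in\mathcal B$ are the members of $U_b:=W_b\setminus\mathcal B$. The branch vertices and terminals induce a tree, and $|U_b|\ge d/3$ equals the number of other branch vertices not adjacent to $b$. From now on, we consider only demands that join terminals of non-adjacent branch vertices. For the link of such a demand $\{w,w'\}$,
\begin{equation}\label{eq:avoid}
\text{$P$ touches no branch vertex, and no terminal other than $w$ and $w'$.}
\end{equation}
Since $w$ and $w'$ touch branch vertices, $P$ contains no terminal.

\medskip\noindent\textbf{Step 3. Pairing the terminals.}
Independently for each $b\in\mathcal B$, take a uniformly random bijection $\sigma_b$ from the other branch vertices not adjacent to $b$ onto $U_b$. A demand \emph{occurs} if it equals $\{\sigma_b(b'),\sigma_{b'}(b)\}$ for some $b,b'$. The following claim is an instance of the lopsided local lemma of Erd\H{o}s and Spencer \cite{ES}.

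\begin{claim}\label{cl:pair}
For every family $\mathcal F$ of forbidden demands, the event $\mathcal G(\mathcal F)$ that none of them occurs has positive probability. Given $\mathcal G(\mathcal F)$, each demand occurs with probability at most $18/d^2$.
\end{claim}

We use induction on $|\mathcal F|$. Positivity follows by applying the claim to $\mathcal F$ with one member removed. Let $e=\{w,w'\}$, where $w\in U_b$ and $w'\in U_{b'}$. Let $\mathcal F_1$ consist of the members of $\mathcal F$ that contain $w$ or $w'$, or join $U_b$ to $U_{b'}$, and put $\mathcal F_2:=\mathcal F\setminus\mathcal F_1$. By Step 1, $|\mathcal F_1|\le3d^{1.95}$.

Take an outcome in $\mathcal G(\mathcal F_2)$ in which $e$ occurs, and any $(z,z')\in U_b\times U_{b'}$. Exchange the values $w,z$ in $\sigma_b$ and the values $w',z'$ in $\sigma_{b'}$. The result lies in $\mathcal G(\mathcal F_2)$ and determines both $(z,z')$ and the original outcome. Hence $\Prb(e\text{ occurs}\mid\mathcal G(\mathcal F_2))\le9/d^2$. If $\mathcal F_1\ne\varnothing$, induction gives $\Prb(\mathcal G(\mathcal F_1)\mid\mathcal G(\mathcal F_2))\ge1-54d^{-0.05}\ge1/2$. The claim follows. \hfill$\blacksquare$

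\medskip
By Claim~\ref{cl:pair} and \eqref{eq:sum}, we can fix the bijections so that the set $\mathcal D$ of occurring demands contains no forbidden demand and $\sum_{e\in\mathcal D}a_e^{0.9}=O(d^2)$.

\medskip\noindent\textbf{Step 4. The paths.}
The \emph{core} of a link is the set $\{X_t,X'_t:1\le t\le\ell\}$. It has at most $\log d$ vertices and at most $\exp(\log^3d)$ possible values. We apply Lemma~\ref{lem:select} to independent samples of the cores for $e\in\mathcal D$. Condition (S2) follows from (L4), as no core contains a terminal.

Fix $I\subseteq\mathcal D$. For $e\in I$, put $f_{e,t}(z):=\Prb(X_t=z)+\Prb(X'_t=z)$, and for $t\in\{1,2\}$ put $f_t:=\sum_{e\in I}f_{e,t}$. A vertex $z$ is a possible first step from at most two terminals, since each $x_i$ has at most one non-backtracking walk of length at most three to $z$. Similarly, $z$ is a possible second step from at most one terminal of each branch vertex. So (L3) gives $\|f_t\|_\infty=O(1/d)$ for $t\in\{1,2\}$.

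Let $\Phi$ consist of $f_1$, $f_2$ and all $f_{e,t}$ with $e\in I$ and $3\le t\le\ell$. Then $\sum_{f\in\Phi}\|f\|_1\le2\ell|I|$, and (L3) gives
\begin{align*}
\sum_{f\in\Phi}\|f\|_\infty&=O\Bigl(d^{-1}+d^{-3}\sum_{e\in I}a_e^{1.03}\Bigr)=O(d^{-0.85}),\\
\sum_{f\in\Phi}\|f\|_*&=O\Bigl(|I|^{2/3}d^{-1/3}+d^{-1}\sum_{e\in I}a_e^{0.45}\Bigr)=O(|I|^{1/2}).
\end{align*}
In the first line we used $a_e\le d^{1.1}$, and in the second we used $|I|\le d^2$ and the Cauchy--Schwarz inequality. The first line gives (S1). By Lemma~\ref{lem:girth}, the sum in (S3) is at most $\sum_{f,f'\in\Phi}\langle f,f'\rangle=O(|I|)$. So (S3) holds with an absolute constant $\lambda$.

Choose pairwise non-touching cores by Lemma~\ref{lem:select}, and sample the rest of each link conditionally on its core. The joint law of any two links is then at most a constant times the product of their original laws. If their sets $P$ touch, then a vertex visited by one of them at a time $t>\ell$ touches a vertex visited by the other at a time at most $t$. By (L3), this has probability $O\bigl(\sum_{t>\ell}t\,d^{100}a_0^{-t/6000}\bigr)=o(d^{-4})$. So in some outcome, the sets $P$ of all links in $\mathcal D$ are pairwise non-touching.

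For each $\{w,w'\}\in\mathcal D$, take a shortest $w,w'$-path in $G[P\cup\{w,w'\}]$. By \eqref{eq:avoid}, these paths and the tree of branch vertices and terminals form an induced subdivision of $K_{d+1}$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:all}}\label{sec:all}

As in \cite{GH,KW}, we partition the graph into trees and keep a random subfamily. We avoid any reduction of the maximum degree by sampling against out-neighbors only, and by capping the number of auxiliary edges in each branch before applying Theorem~\ref{thm:Mader}.

\begin{proof}
By Theorem~\ref{thm:TV}, we may assume that $d:=k\ge4$. Let $G$ be $d$-degenerate with $\delta(G)\ge d$ and $g(G)\ge115$, and orient it with out-degrees at most $d$. Take a maximal set of \emph{roots} at pairwise distance at least $23$. A breadth-first forest grown from the roots partitions $G$ into trees $T_y$ of depth at most $22$, where $T_y$ contains the ball of radius $11$ around its root $y$. These trees are induced, and at most one edge joins any two of them. If an edge joins $T_y$ and $T_{y'}$, let $P_{yy'}$ be the $y,y'$-path in $G[T_y\cup T_{y'}]$.

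Fix a root $y$ and $d$ of its neighbors. The descendants of each of these neighbors form a \emph{branch}, which has at least $(d-1)^{10}$ vertices of depth $11$. Each such vertex $s$ lies on some path $P_{yy_s}$, because every leaf of $T_y$ has a neighbor outside $T_y$. Let $R_s$ be the set of roots other than $y$ whose tree contains a vertex of $P_{yy_s}$ or an out-neighbor of one. Only the at most $24$ vertices of this path with depth at least $11$ can have neighbors outside their own tree. Hence $|R_s\setminus\{y_s\}|\le24d$. Moreover, each member of $R_s$ is reached from $y$ by a path through $s$ of length at most $34+1+22=57$. Since $g(G)>114$, the sets $R_s$ are pairwise disjoint.

Choose each root independently with probability $1/(24d+1)$. Independently, give each pair of roots a uniformly random \emph{owner} among its two members. For a chosen root $y$, call $s$ \emph{successful} if $y_s$ is the only chosen member of $R_s$ and $y$ owns $yy_s$. Given that $y$ is chosen, these events are independent. Put $q:=(d+1)^2$. The expected number of successes in a branch is at least
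\[
\frac{(d-1)^{10}}{2e(24d+1)}\ge4.4q.
\]
By Chernoff's inequality, there are fewer than $3q$ with probability at most $e^{-0.22q}$.

Define a graph $H$ on the chosen roots as follows. For each branch of each chosen $y$, include the edges $yy_s$ for $3q$ successful vertices $s$, or for all of them if there are fewer. As $3de^{-0.22q}<0.1$, some outcome has $e(H)>(3dq-0.1q)|H|$. By Theorem~\ref{thm:Mader}, $H$ has a $(q+1)$-connected subgraph $H'$ with $e(H')>(3dq-1.1q)|H'|$. No vertex owns more than $3dq$ edges. So at least $0.45|H'|\ge d+1$ vertices own at least $3dq-2q$ edges of $H'$, and therefore at least $q$ in each branch.

Take a set $S$ of $d+1$ such vertices. Greedily choose one owned edge of $H'$ in each branch of each vertex of $S$, so that the other ends are distinct and lie outside $S$. The graph $H'-S$ is $d(d+1)$-connected and has at least $5\binom{d+1}2|H'|$ edges. By Theorem~\ref{thm:TW}, the chosen edges extend to a subdivision of $K_{d+1}$ in $H'$ with branch vertices $S$.

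Let $e,f$ be edges on different paths of this subdivision. The paths $P_e$ and $P_f$ can share only a common end $y\in S$ of $e$ and $f$, since they use different branches of $T_y$. Suppose that $v\in P_f$ is an out-neighbor of $u\in P_e$, and let $v\in T_y$. The root $y$ is chosen, so it is an end of $e$ as well as of $f$. If $u\notin T_y$, then $uv$ is the unique edge between the two trees of $e$. This gives $v\in P_e\cap P_f=\{y\}$, which is impossible as $N[y]\subseteq T_y$. So $uv$ is an edge of $T_y$, and one of its ends is $y$.

Finally, for each path of the subdivision, take a shortest path between its ends in the subgraph of $G$ induced by the corresponding paths $P_e$. These paths form an induced subdivision of $K_{d+1}$.
\end{proof}

\section{Concluding remarks}

Kuang and Wang \cite{KW} obtained their lower bound from projective planes of odd order. Random induced subgraphs of the same incidence graphs work for all large $k$, which completes the proof of Theorem~\ref{thm:main}.

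\begin{proposition}\label{prop:lower}
For all sufficiently large $k$, there is a graph with minimum degree at least $k$ and girth at least $6$ that has no induced subdivision of $K_{k+1}$.
\end{proposition}

\begin{proof}
Let $q\in[3k,6k]$ be prime, and let $\Gamma$ be the incidence graph of $PG(2,q)$. Keep each vertex independently with probability $1/2$. With high probability, every vertex has at least $k$ kept neighbors. For a set $S$ of $k+1$ vertices, at most $\binom{k+1}2$ vertices of $\Gamma$ have exactly two neighbors in $S$. At least $0.9\binom{k+1}2$ of these are kept with probability $\exp(-\Omega(k^2))$. As there are $\exp(O(k\log k))$ sets $S$, with high probability this happens for none of them.

Suppose that the resulting graph contains an induced subdivision $H$ of $K_{k+1}$, with branch vertices $S$. Let $X$ and $Y$ be its two vertex classes, with $|X|\le|Y|$. As $\Gamma$ is $C_4$-free, $S$ spans $O(k^{3/2})$ edges. Hence $|Y|=\Omega(k^2)$ and $e(H)=O(|Y|)$. The expander mixing lemma for $\Gamma$ (see \cite{Hae}) states that
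\[
e_\Gamma(X,Y)\ge\frac{q+1}{q^2+q+1}|X||Y|-\sqrt{q|X||Y|}.
\]
It follows that $|X|=O(k)$. Every path of $H$ of length at least three between branch vertices has an internal vertex in $X$. So all but $O(k^{3/2})$ of the $\binom{k+1}2$ paths have length two. Their middle vertices have exactly two neighbors in $S$, a contradiction.
\end{proof}

Our proof of Theorem~\ref{thm:main} needs $k$ to be large, since its concentration arguments must overcome large absolute constants. For $4\le k<k_0$, we prove only that $h(k)\le115$.

\begin{problem}
Is $h(k)\le7$ for every $k\ge3$?
\end{problem}

\begin{thebibliography}{99}
\small
\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi, A note on Ramsey numbers, \emph{J. Combin. Theory Ser. A} 29 (1980), 354--360.
\bibitem{AS} N. Alon and J. Spencer, \emph{The Probabilistic Method}, 3rd ed., Wiley, 2008.
\bibitem{ADDJS} I. Alth\"ofer, G. Das, D. Dobkin, D. Joseph and J. Soares, On sparse spanners of weighted graphs, \emph{Discrete Comput. Geom.} 9 (1993), 81--100.
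\bibitem{BT} B. Bollob\'as and A. Thomason, Proof of a conjecture of Mader, Erd\H{o}s and Hajnal on topological complete subgraphs, \emph{European J. Combin.} 19 (1998), 883--887.
\bibitem{dCS} D. de Caen and L. Sz\'ekely, The maximum size of 4- and 6-cycle free bipartite graphs on $m,n$ vertices, in \emph{Sets, Graphs and Numbers}, North-Holland, 1992, 135--142.
\bibitem{Die} R. Diestel, \emph{Graph Theory}, 5th ed., Springer, 2017.
\bibitem{ES} P. Erd\H{o}s and J. Spencer, Lopsided Lov\'asz local lemma and Latin transversals, \emph{Discrete Appl. Math.} 30 (1991), 151--154.
\bibitem{Fre} D. Freedman, On tail probabilities for martingales, \emph{Ann. Probab.} 3 (1975), 100--118.
\bibitem{GH} A. Gir\~ao and Z. Hunter, Induced subdivisions of $K_{d+1}$ in graphs of high girth, arXiv:2603.09521.
\bibitem{Hae} W. Haemers, Interlacing eigenvalues and graphs, \emph{Linear Algebra Appl.} 226--228 (1995), 593--616.
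\bibitem{HMMS} Z. Hunter, A. Milojevi\'c, P. Morawski and B. Sudakov, Nearly tight bounds for induced subdivisions, arXiv:2607.06444.
\bibitem{Joh} A. Johansson, Asymptotic choice number for triangle free graphs, DIMACS technical report, 1996.
\bibitem{KS} J. Koml\'os and E. Szemer\'edi, Topological cliques in graphs II, \emph{Combin. Probab. Comput.} 5 (1996), 79--90.
\bibitem{KW} P. Kuang and Y. Wang, Induced subdivisions in graphs of large girth, arXiv:2605.17218.
\bibitem{KO02} D. K\"uhn and D. Osthus, Topological minors in graphs of large girth, \emph{J. Combin. Theory Ser. B} 86 (2002), 364--380.
\bibitem{KO06} D. K\"uhn and D. Osthus, Improved bounds for topological cliques in graphs of large girth, \emph{SIAM J. Discrete Math.} 20 (2006), 62--78.
\bibitem{LM} H. Liu and R. Montgomery, A proof of Mader's conjecture on large clique subdivisions in $C_4$-free graphs, \emph{J. Lond. Math. Soc.} 95 (2017), 203--222.
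\bibitem{Mader98} W. Mader, Topological subgraphs in graphs of large girth, \emph{Combinatorica} 18 (1998), 405--412.
\bibitem{Mader99} W. Mader, An extremal problem for subdivisions of $K_5^-$, \emph{J. Graph Theory} 30 (1999), 261--276.
\bibitem{McD} C. McDiarmid, On the method of bounded differences, in \emph{Surveys in Combinatorics}, Cambridge Univ. Press, 1989, 148--188.
\bibitem{TW} R. Thomas and P. Wollan, An improved linear edge bound for graph linkages, \emph{European J. Combin.} 26 (2005), 309--324.
\bibitem{TV} N. Trotignon and K. Vu\v{s}kovi\'c, On triangle-free graphs that do not contain a subdivision of the complete graph on four vertices as an induced subgraph, \emph{J. Graph Theory} 84 (2017), 233--248.
\end{thebibliography}

\end{document}
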